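\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\overline{B}}
\newcommand{\lT}{\underline{\Theta}}
\newcommand{\uT}{\overline{\Theta}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Taylor expansions and harmonic coordinates on planar fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that harmonic functions on the Sierpi\'nski carpet have Taylor expansions of every order at every point. More generally, let $X$ be an annularly connected subset of the plane carrying a strongly recurrent Dirichlet form with two-sided heat kernel estimates. For each $k$, we construct a canonical $(2k+1)$-dimensional space of entire harmonic functions which plays the part of the harmonic polynomials of degree at most $k$. Neither symmetry nor self-similarity is assumed. There are three main applications. First, we classify the harmonic functions of polynomial growth. Second, we show that \emph{two} entire harmonic functions determine, up to constants, the optimal modulus of continuity of harmonic functions at every point. This gives the sharp form of the generalized reverse H\"older inequality on the Sierpi\'nski carpet cable system. Third, these two functions embed the carpet in the plane, and in these coordinates every harmonic function is of class $C^{1,\theta}$.
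\end{abstract}

\section{Introduction}

We start from a classical fact. Let $u$ be harmonic in a disc $B(x,R)\subseteq\R^2$. For any $k\ge1$, there is a harmonic polynomial $h$ of degree at most $k$ such that
$$\operatorname{osc}_{B(x,r)}(u-h)\le C_k\left(\frac rR\right)^{k+1}\operatorname{osc}_{B(x,R)}u\quad\text{for any }r\le R.$$
These polynomials form a space of dimension $2k+1$ which does not depend on $x$ or $R$, and the remainder decays faster than \emph{every} non-constant element of this space. The gradient estimate and the Liouville theorems are consequences. Versions with variable coefficients hold when the coefficients are regular \cite{Ber55} or periodic \cite{AL89}. They are proved by comparison with a constant coefficient operator.

On a fractal, no such comparison is available. On the Sierpi\'nski gasket, it is replaced by finite ramification: the harmonic functions on a cell form a three-dimensional space, and one passes to smaller cells by explicit matrices. This underlies the work of Kusuoka \cite{Kus89} on energy measures, the harmonic coordinates of Kigami \cite{Kig93,Kig08} and Teplyaev \cite{Tep08}, and the Taylor approximations of Strichartz \cite{Str00}. It also underlies the proofs of the generalized reverse H\"older inequality by Devyver, Russ, Yang \cite{DRY23}; see \cite{GS26} for further p.c.f. examples.

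The Sierpi\'nski carpet is infinitely ramified, and much less is known about its harmonic functions. Barlow and Bass \cite{BB92,BB99} proved the Harnack inequality and sub-Gaussian heat kernel estimates. Hino \cite{Hin10} studied derivatives defined almost everywhere with respect to energy measures. Gao and Yang \cite{GY24} proved that on an $\alpha$-regular space with sub-Gaussian heat kernel estimates and walk dimension $\beta>\alpha$, harmonic functions are $(\beta-\alpha)$-H\"older continuous. They asked about the sharpness of this estimate on the carpet; see also \cite[Section 5]{ABCRST}. Even the best H\"older exponent, however, describes only the worst points and says nothing about differentiability.

Our first aim is to prove the full expansion above on the carpet, and on every strongly recurrent planar space whose annuli are connected. Our second aim is to deduce continuity and gradient estimates which are sharp at each point. Our third aim is to construct harmonic coordinates on the carpet. As far as we know, neither expansions nor harmonic coordinates were previously available there.

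For the unbounded Sierpi\'nski carpet $X$, the results of first order can be summarized as follows. There is a canonical harmonic map $H=(h_1,h_2):X\to\R^2$, defined up to affine transformations, such that:
\begin{itemize}
\item $H$ is a homeomorphism onto a closed subset of $\R^2$;
\item every harmonic function on an open subset of $X$ is locally of the form $f\circ H$ with $f\in C^{1,\theta}(\R^2)$;
\item the energy measures of $h_1,h_2$ are doubling, and $\{f\circ H:f\in C^1_c(\R^2)\}$ is a core of the Dirichlet form;
\item every entire harmonic function which is not an affine function of $H$ grows faster than $H$ by a positive power.
\end{itemize}

We write $C,c$ for positive constants whose values can vary from line to line, and $a\asymp b$ for $ca\le b\le Ca$. A path is a continuous image of a compact interval, and it lies in $X$ unless we say otherwise.

\section{Statement of the main results}

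Let $X$ be an unbounded closed subset of $\R^2$ with the Euclidean metric, $m$ a Radon measure with support $X$, and $(\E,\F)$ a strongly local regular Dirichlet form on $L^2(X;m)$ with energy measure $\Gamma$; see \cite{FOT11}. We call $(X,m,\E,\F)$ a \emph{planar metric measure Dirichlet (MMD) space}, and we fix a point $o\in X$. A function is harmonic in an open set $U\subseteq X$ if it is continuous, belongs locally to $\F$, and satisfies $\E(u,\varphi)=0$ for any $\varphi\in\F\cap C_c(U)$. It is \emph{entire} if $U=X$. Denote
$$B(x,r)=\{y\in X:|y-x|<r\},\quad\cB(x,r)=\{y\in X:|y-x|\le r\},\quad\|u\|_{x,r}=\operatorname{osc}_{\cB(x,r)}u,$$
and let $S(x,r)\subseteq\R^2$ be the \emph{whole} circle with center $x$ and radius $r$.

As in \cite{GY24}, let $\Phi(r)=r^{\alpha_1}$, $\Psi(r)=r^{\beta_1}$ for $r<1$, and $\Phi(r)=r^{\alpha_2}$, $\Psi(r)=r^{\beta_2}$ for $r\ge1$, where $\beta_i\ge2$. We assume the strongly recurrent condition $0<\alpha_i<\beta_i$ for $i=1,2$, and denote $\cR=\Psi/\Phi$.

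We say that V($\Phi$) holds if $m(B(x,r))\asymp\Phi(r)$ for any $x\in X$, $r>0$. We say that HK($\Psi$) holds if the heat kernel $p_t(x,y)$ exists and is bounded from above and from below, with different constants, by
$$\frac{C_1}{\Phi(\Psi^{-1}(t))}\exp\left(-\Upsilon(C_2|x-y|,t)\right),\quad\text{where }\Upsilon(R,t)=\sup_{s>0}\left(\frac Rs-\frac t{\Psi(s)}\right).$$

Let $r_*\ge0$. We say that the annular connectivity condition AC($r_*$) holds if there exists $A\ge2$ such that:
\begin{enumerate}
\item[(i)] any $x,y\in X$ are joined by a path of length at most $A|x-y|$;
\item[(ii)] for any $x\in X$ and $r>r_*$, any two points of $X\cap S(x,Ar)$ are joined by a path in $B(x,A^2r)\setminus B(x,r)$.
\end{enumerate}
The unbounded carpet satisfies AC(0), and the carpet cable system satisfies AC(1); see Section \ref{sec_eg}.

Let $\cH$ be a finite-dimensional space of entire harmonic functions which properly contains the constants, and let $r_0\ge0$. We say that $\cH$ satisfies the oscillation doubling condition OD if
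\begin{equation}\tag*{OD}
\|h\|_{x,2r}\le C\|h\|_{x,r}\quad\text{for any }h\in\cH,\ x\in X,\ r>r_0.
\end{equation}
Then $\|\cdot\|_{x,r}$ is a norm on $\cH$ modulo constants. For $r_0<r\le R$, let
$$\lT(x,r,R)=\min_h\frac{\|h\|_{x,r}}{\|h\|_{x,R}},\qquad\uT(x,r,R)=\max_h\frac{\|h\|_{x,r}}{\|h\|_{x,R}}.$$
Here and below, such extrema are taken over the functions with non-zero denominator.

We say that $\cH$ satisfies the Taylor expansion condition TE if there exist $C,\eta>0$ with the following property. For any $x\in X$, $R>r_0$, and any $u$ harmonic in a neighborhood of $\cB(x,R)$, there exists $h\in\cH$ with $\|h\|_{x,R}\le C\|u\|_{x,R}$ such that
\begin{equation}\tag*{TE}
\|u-h\|_{x,r}\le C\left(\frac rR\right)^{\eta}\lT(x,r,R)\,\|u\|_{x,R}\quad\text{for any }r\in(r_0,R].
\end{equation}
For the harmonic polynomials of degree at most $k$ in $\R^2$, we have $\lT\asymp(r/R)^k$, and TE holds with $\eta=1$.

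\emph{From now on, $(X,m,\E,\F)$ is a strongly recurrent planar MMD space satisfying} V($\Phi$), HK($\Psi$) \emph{and} AC($r_*$).

\begin{theorem}\label{thm_main}
For any $k\ge1$, there exists a unique space $\cH_k$ of dimension $2k+1$ satisfying {\rm OD} and {\rm TE}. One can take $r_0=Cr_*$, and $C,\eta$ depend only on $k$ and on the constants in the assumptions. Moreover:
\begin{enumerate}
\item[(1)] If $u\notin\cH_k$ is an entire harmonic function and $h\in\cH_k$, then there exists $c=c(u,h)>0$ such that $\|u\|_{o,R}\ge cR^\eta\|h\|_{o,R}$ for all large $R$.
\item[(2)] We have $\cH_1\subseteq\cH_2\subseteq\cdots$, and $\bigcup_k\cH_k$ is the space of all entire harmonic functions of polynomial growth.
\end{enumerate}
\end{theorem}

In the remaining statements, $r_0$, $\lT$ and $\uT$ refer to $\cH_1$. The first one identifies the optimal modulus of continuity.

\begin{theorem}\label{thm_sharp}
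Let $x\in X$ and $r_0<r\le R$. If $u$ ranges over the functions harmonic in a neighborhood of $\cB(x,R)$, then
$$\sup_u\frac{\|u\|_{x,r}}{\|u\|_{x,R}}\asymp\uT(x,r,R),$$
and for any $y\in X$ with $|x-y|=r$,
$$\sup_u\frac{|u(x)-u(y)|}{\|u\|_{x,R}}\asymp\max_{h\in\cH_1}\frac{|h(x)-h(y)|}{\|h\|_{x,R}}.$$
\end{theorem}

Thus the restriction of harmonic functions from a large ball to a small one is governed by a $2\times2$ matrix, as on the gasket. The constants are independent of $R/r$.

\begin{theorem}\label{thm_coord}
Assume that $r_*=0$. Let $1,h_1,h_2$ be a basis of $\cH_1$, and let $H=(h_1,h_2)$.
\begin{enumerate}
\item[(1)] $H$ is a homeomorphism from $X$ onto a closed subset of $\R^2$.
\item[(2)] There exists $\theta\in(0,1)$ such that, for any $u$ harmonic in an open set $U$ and any compact $F\subseteq U$, we have $u=f\circ H$ on $F$ for some $f\in C^{1,\theta}(\R^2)$.
\item[(3)] For any non-constant $h\in\cH_k$, the measure $\Gamma(h,h)$ is doubling, and $\Gamma(h,h)(B(x,r))\asymp\|h\|_{x,r}^2/\cR(r)$.
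\item[(4)] The space $\{f\circ H:f\in C_c^1(\R^2)\}$ is a core of $(\E,\F)$, and
$$\E(f\circ H,f\circ H)=\sum_{i,j=1}^2\int_X\partial_if(H)\,\partial_jf(H)\,\mathrm d\Gamma(h_i,h_j).$$
\end{enumerate}
\end{theorem}

On the gasket, (1) and (4) are due to Kigami \cite{Kig93}; for the doubling property, see \cite{Kig08,Kaj12}. We next give the consequences for the estimates studied in \cite{DRY23,GY24}.

\begin{corollary}\label{cor_cable}
On the Sierpi\'nski carpet cable system, there exist $r_1,C>0$ such that for any $x\in X$, $R\ge2r_1$, and any $u$ harmonic in a neighborhood of $\cB(x,R)$, we have
$$\|\nabla u\|_{L^\infty(B(x,r_1))}\le C\|u\|_{x,R}\max_{h\in\cH_1}\frac{\|\nabla h\|_{L^\infty(B(x,r_1))}}{\|h\|_{x,R}}.$$
Apart from the value of $C$, this is optimal for each $x$ and $R$.
\end{corollary}

\begin{corollary}\label{cor_hk}
Let $t>0$ and $r_j=2^{-j}\Psi^{-1}(t)$. For any $x,z\in X$ and $r_0<r\le\Psi^{-1}(t)$, where $r_0$ still denotes the constant of Theorem \ref{thm_main}, we have
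$$\|p_t(z,\cdot)\|_{x,r}\le\frac{C\exp(-\Upsilon(c|x-z|,t))}{\Phi(\Psi^{-1}(t))}\left(\uT(x,r,\Psi^{-1}(t))+\sum_{j\ge1:\,r_j\ge r}\frac{\Psi(r_j)}t\,\uT(x,r,r_j)\right).$$
\end{corollary}

Inserting the general bound $\uT(x,r,R)\le C\cR(r)/\cR(R)$ recovers, in this range of $r$, the H\"older estimate with exponential terms of \cite{GY24}.

\begin{remark}
The proof is topological. We show that the harmonic extensions of trigonometric polynomials, and their sums with a Green function, have doubling oscillation; a failure would produce a planar copy of $K_{3,3}$. We then show that the saddles of these functions are stable. For a Green function $g$, the set of $h$ such that $g-h$ has a saddle at scale $r$ is non-empty by the Borsuk--Ulam theorem. Stability forces this set to shrink geometrically as $r$ decreases, and its limit is the Taylor polynomial of $g$.

Several of the ideas have classical sources. Obtaining injectivity from the maximum principle and convex boundary data goes back to Rad\'o, Kneser and Choquet; see Tutte \cite{Tut63} for graphs and Alessandrini, Nesi \cite{AN01} for measurable coefficients. Bounds on growth in terms of sign changes appear in \cite{Nad91,NPS05}. Bou-Rabee, Cooperman, Ganguly \cite{BCG} used a planar obstruction to the coexistence of zero, positive and negative sets on graphs. The dimension bound at the end of Section \ref{sec_main} follows the idea of Colding, Minicozzi \cite{CM97}.
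\end{remark}

\begin{remark}
Some connectivity assumption is necessary. On the unbounded Vicsek set, entire harmonic functions are constant on bounded branches, so OD fails. Our method does not apply to non-planar carpets. It reduces the best H\"older exponent on the carpet to a question about two functions, but it does not give its numerical value, and $\eta$ is not explicit.
\end{remark}

Section \ref{sec_pot} collects the potential theory that we need. Section \ref{sec_order} proves the doubling of oscillations, and Section \ref{sec_saddle} treats saddles. Theorem \ref{thm_main} is proved in Section \ref{sec_main} and the other results in Section \ref{sec_app}. Section \ref{sec_eg} verifies the assumptions for carpets.

\section{Potential theory on planar MMD spaces}\label{sec_pot}

We first record some known consequences of V($\Phi$) and HK($\Psi$); see \cite[Theorem 2.1, Sections 3 and 8]{GY24}, \cite[Theorem 4.1]{Kig12} and \cite{GHL15}.

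We have $\F\subseteq C(X)$. Each bounded open set $U$ has a symmetric Green function $g_U$, which is the reproducing kernel of $\F_U=\{u\in\F:u=0\text{ off }U\}$ with respect to $\E$. The function $g_U(z,\cdot)$ is harmonic in $U\setminus\{z\}$, takes values in $[0,g_U(z,z)]$, and satisfies
\begin{equation}\label{eq_green}
|g_U(z,x)-g_U(z,y)|\le C\cR(|x-y|),\qquad g_U(z,z)\ge c\cR(t)\ \text{ if }B(z,t)\subseteq U.
\end{equation}
Hence $\phi_{U,z}=g_U(z,\cdot)/g_U(z,z)$ satisfies
\begin{equation}\label{eq_phi}
0\le1-\phi_{U,z}(y)\le C\frac{\cR(|y-z|)}{\cR(t)}\quad\text{if }B(z,t)\subseteq U.
\end{equation}
If $u$ is harmonic in a neighborhood of $\cB(x,R)$, then
\begin{equation}\label{eq_holder}
\|u\|_{x,r}\le C\frac{\cR(r)}{\cR(R)}\|u\|_{x,R}\quad\text{for any }r\le R.
\end{equation}
The Poincar\'e, Caccioppoli, mean value and elliptic Harnack inequalities hold. In particular, locally uniform limits of harmonic functions are harmonic, and a harmonic function is constant near any local extremum. Since $\F\cap C_c(X)$ is uniformly dense in $C_c(X)$, every continuous function on $\partial U$ has a unique continuous extension which is harmonic in $U$.

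By AC($r_*$), the space $X$ is connected and locally path connected. Being unbounded, it has no non-empty compact open subset.

\begin{lemma}\label{lem_path}
Let $w$ be harmonic in a bounded open set $U$ and continuous on $\overline U$. For any $y\in U$ and $\eps>0$, there is a path in $\overline U$ from $y$ to $\partial U$ on which $w>w(y)-\eps$.
\end{lemma}

\begin{proof}
Let $W$ be the component of $y$ in $U\cap\{w>w(y)-\eps\}$. The set of maximum points of $w$ on $\overline W$ contains some $p\in\partial U$, since otherwise it would be compact and open. Go within $W$ from $y$ to a point close to $p$, then follow a short path towards $p$ until it first leaves $U$.
\end{proof}

By (\ref{eq_phi}), we can fix $K\ge2$ such that $\phi_{B(y,Ks),z}(y)\ge7/8$ for any $y\in X$, $s>0$ and $z\in\cB(y,s)$.

\begin{lemma}\label{lem_hit}
Let $\lambda>0$, and let $Y\subseteq B(y,Ks)$ be an open set which contains $y$ but does not contain $\cB(y,s)$. Let $v\ge-\lambda$ be a continuous function on $Y$ which tends to $\lambda$ at each point of $\partial Y\cap B(y,Ks)$. Assume that near each $p\in Y$ there is a harmonic function $f\ge v$ with $f(p)=v(p)$. Then $v(y)\ge3\lambda/4$.
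\end{lemma}

\begin{proof}
Take $z\in\cB(y,s)\setminus Y$, and let $\phi=\phi_{B(y,Ks),z}$, $G=v+\lambda-2\lambda\phi$. Then $\liminf G\ge0$ at each point of $\partial Y$. If $\inf G<0$, then the infimum is attained on a non-empty compact subset of $Y$. At a point $p$ of this subset, the harmonic function $f+\lambda-2\lambda\phi\ge G$ has a local minimum. It is therefore constant near $p$, and so is $G$. Hence the subset is open, which is impossible. Thus $G(y)\ge0$, which gives the result.
\end{proof}

Part (ii) of AC($r_*$) will be used only through the next lemma.

\begin{lemma}\label{lem_avoid}
Let $N\ge1$, $s>r_*$ and $z_1,\ldots,z_N\in X$. Let $\gamma_1,\gamma_2\subseteq B(x,r)$ be paths of diameter at least $3A^2(10A^2)^Ns$. Then some path in $B(x,3Ar)\setminus\bigcup_jB(z_j,s)$ joins $\gamma_1$ to $\gamma_2$.
\end{lemma}

\begin{proof}
Start with $t=s$. As long as two of the points are at distance less than $5A^2t$, delete one of them and multiply $t$ by $10A^2$. We end with $t\le(10A^2)^Ns$ and a $5A^2t$-separated set of points $z$ such that the balls $B(z,t)$ cover $\bigcup_jB(z_j,s)$.

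Each $\gamma_i$ is connected and has diameter greater than $2At$, so it has a point outside the disjoint balls $\cB(z,At)$. Join these two points by a path of length at most $2Ar$. For each $z$ in turn, replace the part between the first and the last visit to $\cB(z,At)$ by a path in $B(z,A^2t)\setminus B(z,t)$. The new part misses the balls with other centers. Since $A^2t\le r$, the final path lies in $B(x,3Ar)$.
\end{proof}

\section{Functions of finite order}\label{sec_order}

For $\rho>0$, denote
$$\Omega=B(o,\rho),\qquad S=S(o,\rho),\qquad Z=\Omega\cup S.$$
Then $Z$ is a compact subset of $\R^2$. We say that $w\in C(Z)$ has \emph{order at most $n$} if, for any $a\in\R$, each of the sets $\{w\ge a\}$ and $\{w\le a\}$ has at most $n$ connected components.

Let $\lambda>0$, and let $F\subseteq\{|w|<\lambda\}$ be compact and connected. A \emph{fork} on $F$ is a union of three arcs in $\Omega$ which start at a common point and are otherwise disjoint, such that the arcs end in $F$, $\{w=\lambda\}$ and $\{w=-\lambda\}$ respectively, and all their other points lie in $\{|w|<\lambda\}\setminus F$.

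\begin{lemma}\label{lem_fork}
If $w$ has order at most $n$, then there are at most $2n^2$ pairwise disjoint forks on $F$.
\end{lemma}

\begin{proof}
Among $2n^2+1$ forks, three end in the same component $F_+$ of $\{w\ge\lambda\}$ and in the same component $F_-$ of $\{w\le-\lambda\}$. For small $\eps$, the closed $\eps$-neighborhoods of $F,F_+,F_-$ in $\R^2$ are disjoint and arcwise connected. Each of them meets only the corresponding arc of each of the three forks. Stop each arc when it first meets its neighborhood, and join the three stopping points in each neighborhood by a finite tree. We obtain a plane graph with $K_{3,3}$ as a minor, which is impossible.
\end{proof}

The next lemma produces forks. We say that a set $O$ \emph{reaches} a set $F$ in a ball $B$ if some path in $B$ has its last point in $F$ and all its other points in $O$.

\begin{lemma}\label{lem_signs}
Let $w$ be harmonic in $B=B(y,Ks)$, with $|w(y)|<\lambda\le\max_{\cB(y,s)}|w|$. Let $Y$ be the component of $y$ in $B\cap\{|w|<\lambda\}$.
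\begin{enumerate}
\item[(1)] If $|w(y)|\le\lambda/2$, then $Y$ reaches both $\{w=\lambda\}$ and $\{w=-\lambda\}$ in $B$.
\item[(2)] Let $D$ be a union of components of $B\cap\{w>0\}$ with $\sup_Dw<\lambda$, and let $\gamma$ be a compact set with $y\in\gamma\cap B\subseteq D$. Then some component of $Y\setminus\gamma$ reaches each of $\gamma$, $\{w=\lambda\}$ and $\{w=-\lambda\}$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\partial Y\cap B$. Then $|w(p)|=\lambda$. If $q\in Y$ is close to $p$, then a short path from $q$ to $p$ first leaves $Y$ at a point where $w=w(p)$. We use this observation in both parts.

(1) If $Y$ does not reach $\{w=-\lambda\}$, then $w=\lambda$ on $\partial Y\cap B$. Lemma \ref{lem_hit} gives $w(y)\ge3\lambda/4$, a contradiction. The same argument applies to $-w$.

(2) Since $Y$ is path connected and contains $y\in\gamma$, every component of $Y\setminus\gamma$ reaches $\gamma$. Suppose that none reaches both levels. Let $O$ be the union of those which reach $\{w=\lambda\}$, and define
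$$v=w\ \text{ on }O\setminus D,\qquad v=-w\ \text{ on the rest of }Y.$$
Near a point of $Y\cap D$, and near a point of $Y\setminus(\gamma\cup O)$, the function $v=-w$ is harmonic. Any other point $p$ of $Y$ lies in $O\setminus D$. Near such a point, $v=w-2w1_D$. This function is continuous because $w=0$ on $\partial D\cap B$, and it satisfies $v\le w$ with equality at $p$.

Now let $p\in\partial Y\cap B$. Then $p\notin\overline D$, so short paths ending at $p$ miss $\gamma$. By the observation, any $q\in Y$ close to $p$ lies in a component of $Y\setminus\gamma$ which reaches $\{w=w(p)\}$. Hence $v(q)=|w(q)|$, and this tends to $\lambda$ as $q\to p$. Lemma \ref{lem_hit} gives $v(y)>0$, whereas $v(y)=-w(y)<0$.
\end{proof}

We say that $(x,r)$ is \emph{admissible} for $w$ if
$$r>r_0,\qquad B(x,Lr)\subseteq\Omega,\qquad w\text{ is harmonic in }B(x,Lr).$$
Here $r_0=L_0r_*$, and $L,L_0$ are large constants depending on $n$ and on the assumptions, but not on $\rho$ or $w$. We will enlarge them finitely many times, so that each result can be applied at nearby points and comparable radii in the proofs that follow it.

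\begin{proposition}\label{prop_doubling}
If $w$ has order at most $n$ and $(x,r)$ is admissible for $w$, then $\|w\|_{x,2r}\le C\|w\|_{x,r}$, where $C$ does not depend on $\rho,w,x,r$.
\end{proposition}

\begin{proof}
We may assume that $w(x)=0$. Let $M(t)=\max_{\cB(x,t)}|w|$. Let $s=\eps r$ and $s'=(3A+3)s$. A closed disc of radius $3Ks'$ contains at most $N_0$ points of any $s$-separated set, where $N_0$ is independent of $\eps$. Let $N=(2N_0+1)(2n^2+1)$, and fix $\eps$ such that
$$3A^2(10A^2)^Ns\le\frac r{8A},\qquad3Ks'\le\frac r4.$$
We take $L\ge13A$ and $L_0\ge1/\eps$.

Let $V$ be a maximal $s$-separated subset of $B(x,12Ar)$, so that $\#V\le C\eps^{-2}$. We make $V$ a graph by joining points at distance at most $3s$. Suppose that
$$M(2r)>4^{\#V+2}M(r).$$
Among the numbers $4^{-j}M(2r)$, $1\le j\le\#V+1$, we can choose $\lambda$ such that none of the values $\max_{\cB(p,3As)}|w|$, $p\in V$, lies in $[\lambda/2,\lambda]$. Call $p$ \emph{low} if its value is less than $\lambda/2$, and \emph{high} otherwise. Since $M(r)<\lambda/2$, all points of $V_0=V\cap B(x,r/(4A))$ are low.

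First, we find $N$ disjoint chains in $V$ from $V_0$ to the high points. There is a path $\gamma_1\subseteq\cB(x,r/(8A))$ of diameter at least $r/(8A)$. Since $M(2r)>\lambda$, Lemma \ref{lem_path} gives a path $\gamma_2\subseteq B(x,4r)$ of diameter at least $r$ on which $|w|>\lambda$. Given at most $N$ points $z_j\in V$, Lemma \ref{lem_avoid} joins $\gamma_1$ to $\gamma_2$ in $B(x,12Ar)\setminus\bigcup_jB(z_j,s)$. The points of $V$ at distance less than $s$ from this path contain a chain from $V_0$ to a high point, and this chain misses the $z_j$. Menger's theorem now gives the $N$ chains.

Stop the $i$-th chain at the point $y_i$ preceding its first high point. Then $|w|>\lambda$ somewhere in $\cB(y_i,s')$, so $B_i=B(y_i,Ks')$ misses $B(x,r/2)$. By part (i) of AC($r_*$), there is a path $\pi_i$ from $x$ to $y_i$ on which $|w|<\lambda/2$, and each of whose points lies in $B(x,r/4)$ or within $3As$ of the $i$-th chain.

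Second, we separate the chains. Say that $i\ne j$ are in conflict if one of the two chains comes within $3Ks'$ of the last point of the other. At most $N_0$ chains come within this distance of a given $y_i$, so any $l$ indices have at most $N_0l$ conflicts among them. By greedy selection, there are $2n^2+1$ indices with no conflicts. For these indices, the balls $B_i$ are disjoint, and $\pi_j$ misses $B_i$ for $j\ne i$.

Third, we construct forks. Let $Y_i$ be the component of $y_i$ in $B_i\cap\{|w|<\lambda\}$. By Lemma \ref{lem_signs} (1), there is an arc $\tau_i\subseteq B_i$ from $\{w=-\lambda\}$ to $\{w=\lambda\}$ whose other points lie in $Y_i$. The set $\pi_i\cup Y_i$ contains an arc from $x$ which meets $\tau_i$ exactly at its last point. Split this arc into an initial arc $F_i$ and a short terminal arc $\tau_i'\subseteq B_i$. Then the sets $\tau_i\cup\tau_i'$ are $2n^2+1$ disjoint forks on $\bigcup_iF_i$, contradicting Lemma \ref{lem_fork}.

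Hence $M(2r)\le CM(r)$, and the result follows from $M(t)\le\|w\|_{x,t}\le2M(t)$.
\end{proof}

Using part (2) of Lemma \ref{lem_signs}, we obtain a quantitative version of Lemma \ref{lem_path}.

\begin{proposition}\label{prop_ascent}
There exists $\delta>0$, depending only on $n$ and on the assumptions, with the following property. If $w$ has order at most $n$, $(x,r)$ is admissible for $w$, and $\eps>0$, then there is a path in $B(x,r)$ which starts at $x$, lies in $\{w>w(x)-\eps\}$, and ends in $\{w\ge w(x)+\delta\|w\|_{x,r}\}$.
\end{proposition}

\begin{proof}
We may assume that $\|w\|_{x,r}=1$. Let $N=2n^2+1$ and $s=r/(5NK)$. By iterating Proposition \ref{prop_doubling}, there is a constant $\lambda>0$ such that $\|w\|_{y,s}\ge2\lambda$ for any $y\in\cB(x,r/2)$. We may assume that $\eps<\lambda/4$ and, by adding a constant, that $w(x)=\eps$.

Let $D$ be the component of $x$ in $B(x,r)\cap\{w>0\}$. By Lemma \ref{lem_path}, it contains a path $\gamma$ from $x$ to $S(x,r/2)$. Take $y_i\in\gamma$ with $|y_i-x|=ir/(2N)$ for $1\le i\le N$. The balls $B(y_i,Ks)$ are disjoint subsets of $B(x,r)$. If $\sup_Dw<\lambda$, then by Lemma \ref{lem_signs} (2) each of them contains a fork on $\gamma$, contradicting Lemma \ref{lem_fork}. Hence $\sup_Dw\ge\lambda$, and we can take $\delta=\lambda/2$.
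\end{proof}

\section{Saddles}\label{sec_saddle}

Fix $k\ge1$, and take $n=k+1$ from now on. Let $\cP_\rho$ be the space of all $h\in C(Z)$ which are harmonic in $\Omega$ and whose restriction to $S$ is a trigonometric polynomial of degree at most $k$. Its dimension is $2k+1$. For $z\in\Omega$, let $g_z=g_\Omega(z,\cdot)$, extended by zero to $S$.

\begin{lemma}\label{lem_order}
Any $w\in\cP_\rho+\R g_z$ has order at most $k+1$.
\end{lemma}

\begin{proof}
The set $S\cap\{w\ge a\}$ has at most $k$ components, so it suffices to show that each component of $\{w\ge a\}$ meets $S\cup\{z\}$. If one does not, then it lies in a relatively open and closed subset $F$ of the compact set $\{w\ge a\}$ which also misses $S\cup\{z\}$. The maximum points of $w$ on $F$ are local maxima in $X$. They form a compact open set, which is impossible. The same argument applies to $-w$.
\end{proof}

We say that $w$ has a \emph{saddle at $(x,r)$ with margin $\mu>0$} if there are paths $\sigma_i^+,\sigma_i^-$ in $\cB(x,r)$, $0\le i\le k$, from $x$ to points $\xi_i^+,\xi_i^-\in S(x,r)$, such that these $2k+2$ points are distinct, their signs alternate around the circle, and
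\begin{equation}\label{eq_saddle}
w(\xi_i^+)\ge\max_{\sigma_j^-}w+\mu,\qquad w(\xi_i^-)\le\min_{\sigma_j^+}w-\mu\qquad\text{for any }i,j.
\end{equation}
The model is $\operatorname{Re}\zeta^{k+1}$ at the origin of the complex plane. If $w$ has such a saddle, then so does any non-zero multiple of $w$, with some margin, and so does $w+w'$ whenever $\|w'\|_{x,r}<\mu$.

\begin{lemma}\label{lem_prolong}
Consider a saddle with margin $\mu$, and a closed disc containing $S(x,r)$. Prolong all its paths within this disc to the boundary circle, in such a way that $w>w(\xi_i^+)-\mu/2$ on the part added to $\sigma_i^+$, and $w<w(\xi_i^-)+\mu/2$ on the part added to $\sigma_i^-$. Then the new endpoints are distinct and their signs alternate.
\end{lemma}

\begin{proof}
For plane paths $\alpha,\beta$, each missing the endpoints of the other, let $I(\alpha,\beta)$ be the degree at $0$ of $(s,t)\mapsto\alpha(s)-\beta(t)$. If the paths lie in a closed disc and end on its boundary, then a linear homotopy to the chords shows that $I(\alpha,\beta)\ne0$ exactly when the two pairs of endpoints separate each other on the circle.

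Given $i\ne i'$, choose $j,j'$ such that $\xi_j^-,\xi_{j'}^-$ separate $\xi_i^+$ from $\xi_{i'}^+$. Let $\alpha$ be the path through $x$ formed by $\sigma_i^+,\sigma_{i'}^+$, and $\beta$ the one formed by $\sigma_j^-,\sigma_{j'}^-$. Then $I(\alpha,\beta)\ne0$. By (\ref{eq_saddle}), each added part misses all the prolonged paths of the opposite sign. By excision, the prolongation does not change $I(\alpha,\beta)$. Hence the $k+1$ new positive endpoints lie in different components of the circle with the new negative endpoints removed. There are at most $k+1$ such components, which gives the result.
\end{proof}

\begin{lemma}\label{lem_nosaddle}
If $B(x,2r)\subseteq\Omega$ and $|x-o|+r<\rho$, then no $h\in\cP_\rho$ has a saddle at $(x,r)$.
\end{lemma}

\begin{proof}
Otherwise, prolong the paths to $S$ by Lemma \ref{lem_path} with $\eps=\mu/2$. By (\ref{eq_saddle}), $h-h(x)$ is positive at the new positive endpoints and negative at the new negative ones. By Lemma \ref{lem_prolong}, it has at least $2k+2$ sign changes on $S$. This is impossible for a trigonometric polynomial of degree at most $k$.
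\end{proof}

\begin{proposition}[Stability]\label{prop_stable}
There exists $c_0>0$ with the following property. Let $w$ have order at most $k+1$, let $(x,r)$ be admissible for $w$, and assume that $w$ has a saddle at $(x,r)$. Then $w+w'$ has a saddle at $(x,2r)$ for any continuous $w'$ with $\|w'\|_{x,2r}\le c_0\|w\|_{x,2r}$.
\end{proposition}

\begin{proof}
Let $\mu$ be the margin. By Proposition \ref{prop_doubling}, there is a constant $c_0>0$ such that $\delta\|w\|_{\xi,r/2}\ge c_0\|w\|_{x,2r}$ for any $\xi\in X\cap S(x,r)$. Prolong $\sigma_i^+$ first by Proposition \ref{prop_ascent} at $(\xi_i^+,r/2)$, and then by Lemma \ref{lem_path} to $S(x,2r)$, both times with $\eps=\mu/4$. On the added part, $w>w(\xi_i^+)-\mu/4$. At the new endpoint,
$$w\ge w(\xi_i^+)+c_0\|w\|_{x,2r}-\mu/4.$$
Prolong $\sigma_i^-$ in the same way, using $-w$. By Lemma \ref{lem_prolong}, we obtain a saddle of $w$ at $(x,2r)$ with margin $\mu/2+c_0\|w\|_{x,2r}$, which exceeds $\|w'\|_{x,2r}$.
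\end{proof}

\begin{proposition}[Existence]\label{prop_exist}
Let $W$ be a $(2k+1)$-dimensional space of functions of order at most $k+1$ which vanish at $x$. Assume that $(x,r)$ is admissible for all of them, and that $\|\cdot\|_{x,r}$ is a norm on $W$. Then some $w\in W$ has a saddle at $(x,r)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the unit sphere of $W$. For a path $\sigma$ in $\cB(x,r)$ from $x$ to $\xi_\sigma\in S(x,r)$, define a continuous function on $\Sigma$ by
$$p_\sigma(w)=\left(w(\xi_\sigma)-\frac\delta2\right)^+\left(\min_\sigma w+\frac\delta4\right)^+.$$
By Proposition \ref{prop_ascent} and Lemma \ref{lem_path}, for each $w\in\Sigma$ there is a path with $p_\sigma(w)>0$. By compactness, there is a finite family of paths such that $\sum_\sigma p_\sigma>0$ on $\Sigma$. Let $\nu_w$ be the probability measure on $S(x,r)$ obtained by placing mass $p_\sigma(w)$ at $\xi_\sigma$ and normalizing.

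Apply the Borsuk--Ulam theorem to the map from the $2k$-dimensional sphere $\Sigma$ to $\R^{2k}$ given by the integrals of $\cos j\vartheta$ and $\sin j\vartheta$, $1\le j\le k$, with respect to $\nu_w$. We obtain $w\in\Sigma$ such that $\nu_w$ and $\nu_{-w}$ give the same integral to every trigonometric polynomial of degree at most $k$.

The supports of these two measures are disjoint, since $w>\delta/2$ on the first and $w<-\delta/2$ on the second. Suppose that they form $2l$ alternating blocks, separated by angles $\vartheta_1,\ldots,\vartheta_{2l}$. Then $\prod_i\sin((\vartheta-\vartheta_i)/2)$ has degree $l$ and has opposite signs on the two supports. Hence $l\ge k+1$. The paths leading to $2k+2$ alternating points form a saddle with margin $\delta/4$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

We will obtain $\cH_k$ as a limit of $\cP_\rho$. We first check that no dimension is lost on restricting to a fixed ball.

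\begin{lemma}\label{lem_norm}
Let $x\in X$ and $r>r_0$. For all large $\rho$, $\|\cdot\|_{x,r}$ is a norm on $\cP_\rho$ modulo constants.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $\rho\to\infty$, there are $h_\rho\in\cP_\rho$ with $h_\rho=0$ on $\cB(x,r)$ and $\max_S|h_\rho|=1$. By Proposition \ref{prop_doubling}, $h_\rho=0$ on $B(o,\rho/(4L))$ for large $\rho$. We may assume that the boundary values converge, as functions of the angle, to a non-zero trigonometric polynomial, which has at most $2k$ zeros. Hence, for any fixed $\eps>0$ and all large $\rho$, we have $|h_\rho|\ge c(\eps)>0$ on $S$ outside at most $2k$ arcs of length $\eps\rho$.

Choose a point $z_j\in X$ on each of these arcs which meets $X$. Both $B(o,\rho/(8L))$ and $B(o,3\rho)\setminus\Omega$ contain paths of diameter comparable to $\rho$. If $\eps$ is small enough, then Lemma \ref{lem_avoid} with $s=2\eps\rho$ gives a path from $B(o,\rho/(8L))$ to $X\setminus\Omega$ which misses all the balls $B(z_j,2\eps\rho)$. Let $y$ be its first point at distance $Lr$ from $X\setminus\Omega$. Applying Proposition \ref{prop_doubling} to successive balls of radius $r$ along the path, we have $h_\rho(y)=0$.

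There is $\xi\in X\cap S$ with $|\xi-y|\le ALr$. For large $\rho$, it lies outside the exceptional arcs, so $|h_\rho(\xi)|\ge c(\eps)$. Let $U=B(\xi,\sqrt\rho)$. Since $h_\rho$ is $C/\rho$-Lipschitz on $S$, the maximum principle gives
$$|h_\rho-h_\rho(\xi)|\le C\rho^{-1/2}+2(1-\phi_{U,\xi})\quad\text{in }\Omega\cap U.$$
By (\ref{eq_phi}), the right-hand side at $y$ tends to $0$, a contradiction.
\end{proof}

The main step is the expansion of a Green function. Let $\lT_\rho$ be defined as $\lT$, with $\cP_\rho$ in place of $\cH$.

\begin{proposition}\label{prop_green}
There exist $C,\eta>0$ such that the following holds for any $x\in X$, $R>4r_0$, and all $\rho\ge\rho(x,R)$. For any $z\in\Omega\setminus B(x,LR)$, there exists $h\in\cP_\rho$ with $\|h\|_{x,R}\le C\cR(R)$ and
$$\|g_z-h\|_{x,r}\le C\left(\frac rR\right)^\eta\lT_\rho(x,r,R)\,\cR(R)\quad\text{for any }r\in(2r_0,R].$$
\end{proposition}

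\begin{proof}
Write $g=g_z$, $R_j=2^{-j}R$ and $\|\cdot\|_j=\|\cdot\|_{x,R_j}$, where $j\ge0$ ranges over the indices with $R_j>r_0$. We work modulo constants. By (\ref{eq_green}), $\|g\|_0\le C\cR(R)$. If $\|g-h\|_0=0$ for some $h\in\cP_\rho$, then we are done. Otherwise, by Lemma \ref{lem_order}, Lemma \ref{lem_norm} and Proposition \ref{prop_doubling}, each $\|\cdot\|_j$ is a norm on the $(2k+1)$-dimensional space $(\cP_\rho+\R g)/\R$. Let
$$\cS_j=\{h\in\cP_\rho:g-h\text{ has a saddle at }(x,R_j)\}.$$
By Proposition \ref{prop_exist} and Lemma \ref{lem_nosaddle}, $\cS_j\ne\emptyset$. For any $h\in\cS_{j+1}$ and $h'\in\cP_\rho$, we have
\begin{gather}
h+h'\in\cS_j\quad\text{if }\|h'\|_j\le c_0\|g-h\|_j,\label{eq_S1}\\
c_0\|g-h\|_j\le\|g-h'\|_j.\label{eq_S2}
\end{gather}
Indeed, (\ref{eq_S1}) is Proposition \ref{prop_stable}. If (\ref{eq_S2}) failed, then the same proposition would give a saddle of $(g-h)-(g-h')\in\cP_\rho$, contradicting Lemma \ref{lem_nosaddle}. In particular, $\cS_{j+1}\subseteq\cS_j$.

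Let $d_j$ be the diameter of $\cS_j$ with respect to $\|\cdot\|_0$. By (\ref{eq_S2}) with $j=0$ and $h'=0$, we have $\|h\|_0\le C\cR(R)$ on $\cS_1$. If $h,h'\in\cS_{j+1}$, then (\ref{eq_S2}) with the roles of $h,h'$ exchanged gives
$$\|h-h'\|_j\le(1+c_0^{-1})\|g-h\|_j.$$
Let $c_1=c_0^2/(1+c_0)$. By (\ref{eq_S1}), $h+c_1(h-h')\in\cS_j$, and by symmetry $h'+c_1(h'-h)\in\cS_j$. Therefore $d_j\ge(1+2c_1)d_{j+1}$, and
$$d_j\le C2^{-\eta j}\cR(R)\quad\text{for }j\ge1,\qquad\text{where }\eta=\log_2(1+2c_1).$$

Let $j\ge1$, $h\in\cS_{j+1}$, and let $h'\in\cP_\rho$ be non-constant. By (\ref{eq_S1}), the set $\cS_j$ contains both $h$ and $h+c_0\|g-h\|_j\,h'/\|h'\|_j$. Hence $c_0\|g-h\|_j\le d_j\|h'\|_j/\|h'\|_0$. Minimizing over $h'$, we have
$$\|g-h\|_j\le C2^{-\eta j}\,\lT_\rho(x,R_j,R)\,\cR(R).$$
This also holds for $j=0$, and it extends to the closure of $\cS_{j+1}$. These closures are non-empty, compact and nested, so one $h$ works for all $j$. Proposition \ref{prop_doubling} gives the estimate at the intermediate radii.
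\end{proof}

\begin{lemma}\label{lem_rep}
Let $U=B(x,Ks)$ satisfy $\overline U\subseteq\Omega$. Let $u$ be harmonic in a neighborhood of $\overline U$, with $0\le u\le1$ on $U$. Then there is a signed measure $\nu$ on $\overline U\setminus B(x,s)$, of total variation at most $C/\cR(s)$, such that $u=\int g_z\,\nu(\mathrm dz)$ on $B(x,s)$.
\end{lemma}

\begin{proof}
We may take $K$ large enough that $\phi=\phi_{U,x}\ge1/2$ on $B(x,s)$, by (\ref{eq_phi}). The function $v=\min\{u,2\phi\}$, extended by zero, belongs to $\F_U$. It is superharmonic in $U$ and equals $u$ on $B(x,s)$. By \cite[Section 2.2]{FOT11}, $v=\int g_U(z,\cdot)\,\nu_1(\mathrm dz)$ for a positive Radon measure $\nu_1$ on $U$, and $\nu_1$ vanishes on $B(x,s)$.

For a compact set $F\subseteq U$, let $e_F$ and $\nu_F$ be its equilibrium potential and its equilibrium measure in $U$. Then
$$\nu_1(F)\le\int e_F\,\mathrm d\nu_1=\int v\,\mathrm d\nu_F\le2\int\phi\,\mathrm d\nu_F=\frac{2e_F(x)}{g_U(x,x)}\le\frac C{\cR(s)}.$$
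Finally, $g_U(z,\cdot)=g_z-\int_{\partial U}g_{z'}\,\omega^z(\mathrm dz')$ in $U$, where $\omega^z$ is the harmonic measure of $U$. We take $\nu=\nu_1-\int\omega^z\,\nu_1(\mathrm dz)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
First, we construct $\cH_k$. Fix $r'>r_0$. For large $\rho$, choose an Auerbach basis of the $2k$-dimensional space $\{h\in\cP_\rho:h(o)=0\}$ with the norm $\|\cdot\|_{o,r'}$. By Proposition \ref{prop_doubling} and (\ref{eq_holder}), the basis functions are bounded and equicontinuous on each ball as $\rho\to\infty$. Along a sequence, they converge locally uniformly to entire harmonic functions, which remain independent by the choice of the basis. Let $\cH_k$ be the span of the limits and the constants. Proposition \ref{prop_doubling} gives OD. Hence $\|\cdot\|_{x,r}$ is a norm on $\cH_k/\R$, and $\lT_\rho(x,r,R)\to\lT(x,r,R)$ for $r_0<r\le R$.

Second, we prove TE. Let $R>4r_0$, and let $u$ be harmonic in a neighborhood of $\cB(x,KLR)$ with $0\le u\le1$ on this ball. For large $\rho$, consider the functions $f\in C(\cB(x,R))$ for which some $h\in\cP_\rho$ satisfies
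$$\|h\|_{x,R}\le1,\qquad\|f-h\|_{x,r}\le(r/R)^\eta\,\lT_\rho(x,r,R)\quad\text{for any }r\in(2r_0,R].$$
They form a closed, convex and symmetric set. By Proposition \ref{prop_green}, it contains $cg_z/\cR(R)$ for any $z\in\Omega\setminus B(x,LR)$. By Lemma \ref{lem_rep} with $s=LR$, it contains $cu$. Letting $\rho\to\infty$ and undoing the normalization of $u$, we obtain TE with $\|u\|_{x,KLR}$ in place of $\|u\|_{x,R}$. Apply this with $R/(KL)$ in place of $R$, and enlarge $r_0$. By OD, this changes $\lT$ and the norm of $h$ by bounded factors, and $\lT(x,r,R)\ge c$ for $R/(KL)\le r\le R$. Hence TE holds.

Third, we prove (1) for any space $\cH$ satisfying OD and TE. Let $u\notin\cH$ be entire. If $u$ agreed on every ball with an element of $\cH$, then by OD this element would be the same for all large balls. So for some $r>r_0$, the distance $a$ from $u$ to $\cH$ with respect to $\|\cdot\|_{o,r}$ is positive. For any non-constant $h\in\cH$, TE gives
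$$a\le C\left(\frac rR\right)^\eta\frac{\|h\|_{o,r}}{\|h\|_{o,R}}\|u\|_{o,R}\quad\text{for any }R\ge r,$$
which is (1). It follows that, of any two spaces $\cH,\cH'$ satisfying OD and TE, one contains the other. Otherwise an element of $\cH\setminus\cH'$ and an element of $\cH'\setminus\cH$ would each grow faster than the other. This proves the uniqueness and $\cH_k\subseteq\cH_{k+1}$.

Finally, by OD, the elements of $\cH_k$ have polynomial growth. Conversely, let $u$ be entire with $\|u\|_{o,R}=O(R^d)$, and assume that $u\notin\cH_k$. By (1), all elements of $\cH_k$ satisfy the same growth bound. Let $v(R)$ be the volume of the unit ball of $\|\cdot\|_{o,R}$ in $\cH_k/\R$. Then $v(R)\ge c(k)R^{-2kd}$ for large $R$. On the other hand, by (\ref{eq_holder}) and sampling on a net, the unit ball of $\|\cdot\|_{o,4R}$ is covered by $N(\eps)$ balls of radius $\eps$ for $\|\cdot\|_{o,R}$, where $N(\eps)$ is independent of $k$ and $R$. Hence $v(4R)\le N(\eps)\eps^{2k}v(R)$. Iterating with $\eps=4^{-d-1}$, we have $4^{2k}\le N(\eps)$. Thus $u\in\cH_k$ for large $k$.
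\end{proof}

\section{Proof of the applications}\label{sec_app}

In this section, $k=1$ unless stated otherwise. We need a quantitative form of injectivity.

\begin{lemma}\label{lem_sep}
If $x,y\in X$ and $r=|x-y|>r_0$, then there exists a non-constant $h\in\cH_1$ with $|h(x)-h(y)|\ge c\|h\|_{x,r}$.
\end{lemma}

\begin{proof}
It suffices to prove this for $\cP_\rho$ with $\rho$ large. Consider the closed curve
$$\Sigma=\{h\in\cP_\rho:h(x)=0,\ \|h\|_{x,r}=1\}.$$
Each $h\in\Sigma$ has a unique maximum point $\xi(h)$ on $S$, and $\xi:\Sigma\to S$ is a homeomorphism. By Proposition \ref{prop_doubling}, there is a constant $b>0$ such that $\delta\|h\|_{x,r/3}\ge2b$ and $\delta\|h\|_{y,r/3}\ge2b$ on $\Sigma$. Suppose that $|h(y)|<b/4$ for any $h\in\Sigma$.

Call a path in $Z$ from $x$ to $\xi(h)$ an $h$-path if $h>-b/2$ on it, and $h>b$ at its points outside $B(x,r/3)$. Such a path misses $y$. One exists: use Proposition \ref{prop_ascent}, then Lemma \ref{lem_path}, and then follow $S$ to $\xi(h)$.

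Similarly, there is a path from $y$ to $S$ on which $h<b/2$, with $h<-b$ at its points outside $B(y,r/3)$. It misses all $h$-paths, and it can be continued to infinity outside the disc. Hence a loop formed by two $h$-paths has winding number zero around $y$. So the increment $a(h)$ of $\arg(\cdot-y)$ along an $h$-path depends only on $h$.

If $h'$ is close to $h$, then an $h$-path followed by the short arc from $\xi(h)$ to $\xi(h')$ is an $h'$-path. Hence $a$ is continuous. Then $\arg(x-y)+a\circ\xi^{-1}$ is a continuous branch of $\arg(\cdot-y)$ on $S$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
The lower bounds follow by taking $u\in\cH_1$. For the upper bounds, let $\|u\|_{x,R}=1$ and take $h$ from TE. Then
$$\|u\|_{x,r}\le\|h\|_{x,r}+C\lT(x,r,R)\le C\uT(x,r,R).$$
Similarly, $|u(x)-u(y)|\le|h(x)-h(y)|+C\lT(x,r,R)$. If $h'$ is the function given by Lemma \ref{lem_sep}, then $\lT(x,r,R)\le C|h'(x)-h'(y)|/\|h'\|_{x,R}$, which completes the proof.
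\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_coord}]
Here $r_0=0$. Let $\omega(x,r)=\min_{a\in\R^2,|a|=1}\|a\cdot H\|_{x,r}>0$. By Lemma \ref{lem_sep},
\begin{equation}\label{eq_inj}
|H(x)-H(y)|\ge c\,\omega(x,|x-y|)\quad\text{for }x\ne y.
\end{equation}

(1) By (\ref{eq_inj}), $H$ is injective. By (\ref{eq_holder}), $\omega(o,R)\to\infty$ as $R\to\infty$, so $H$ is proper.

(2) Fix $R>0$ such that $\cB(x,R)\subseteq U$ for any $x\in F$. In this part, $C,c$ may depend on $u,F,R,H$. By OD, there is $N>\eta$, depending only on the assumptions, such that
$$\lT(x,r,R)\asymp\omega(x,r)\ge cr^N\quad\text{for any }x\in F,\ r\le R.$$
By TE, there are bounded vectors $a_x\in\R^2$, $x\in F$, with
$$\|u-a_x\cdot H\|_{x,r}\le Cr^\eta\omega(x,r)\quad\text{for any }r\le R.$$
Let $x,y\in F$ and $0<r=|x-y|\le R/2$. Since $\omega(y,2r)\le\omega(x,3r)\le C\omega(x,r)$, we have
$$|a_x-a_y|\,\omega(x,r)\le\|u-a_x\cdot H\|_{x,r}+\|u-a_y\cdot H\|_{y,2r}\le Cr^\eta\omega(x,r).$$
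Let $\theta=\eta/N$. By (\ref{eq_inj}), $r^\eta\le C|H(x)-H(y)|^\theta$. Hence
\begin{gather*}
|a_x-a_y|\le C|H(x)-H(y)|^\theta,\\
|u(y)-u(x)-a_x\cdot(H(y)-H(x))|\le C|H(x)-H(y)|^{1+\theta}.
\end{gather*}
For $|x-y|>R/2$, these inequalities hold because $|H(x)-H(y)|\ge c$. The Whitney extension theorem \cite[Chapter VI]{Ste70} on $H(F)$ gives $f$.

(3) The Caccioppoli inequality gives $\Gamma(h,h)(B(x,r))\le C\|h\|_{x,2r}^2/\cR(r)$. The mean value and Poincar\'e inequalities give $\|h\|_{x,r/8}^2\le C\cR(r)\Gamma(h,h)(B(x,r))$. Both assertions now follow from OD for $\cH_k$.

(4) Since $H$ is proper, the chain rule \cite[Theorem 3.2.2]{FOT11} gives $f\circ H\in\F\cap C_c(X)$ and the formula. By (1), these functions are uniformly dense in $C_c(X)$.

For the density in $\F$, it suffices to approximate $g=g_U(z,\cdot)$ for bounded open $U$ and $z\in U$, since these kernels span a dense subspace of $\F_U$. Take $\psi_l\in C^1(\R)$ with $\psi_l(0)=0$ such that $\psi_l'$ is non-negative, has compact support in $(0,g(z))$, and increases to $1$ on this interval. The measure $\Gamma(g,g)$ does not charge level sets of $g$, so $\psi_l\circ g\to g$ in $\F$. Near each point of $X$, either $\psi_l\circ g$ is constant or $g$ is harmonic. By (1), (2) and a partition of unity in $\R^2$, we have $\psi_l\circ g=f_l\circ H$ with $f_l\in C_c^1(\R^2)$.
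\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cable}]
Take $r_1=4A(r_0+1)$. Harmonic functions are linear on cables, so $\|\nabla u\|_{L^\infty(B(x,r_1))}\le C\|u\|_{x,2r_1}$. For $h\in\cH_1$, OD and integration along paths give
$$\|h\|_{x,2r_1}\le C\|h\|_{x,r_1/(2A)}\le C\|\nabla h\|_{L^\infty(B(x,r_1))}.$$
The estimate follows from Theorem \ref{thm_sharp}, and its optimality follows by taking $u\in\cH_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_hk}]
We use the telescoping argument of \cite{DRY23,GY24}. Let $u=p_t(z,\cdot)$ and $R_j=2^{-j}\Psi^{-1}(t)$ for $j\ge0$. Let $M$ be the factor in front of the parentheses in the statement. By HK($\Psi$) and the bound on $\partial_tp_t$ in \cite[Section 6]{GY24}, we have $|u|+t|\Delta u|\le M$ on $B(x,2R_0)$ for suitable $C,c$, where $\Delta$ is the generator.

Let $u_j$ be the harmonic function in $B(x,2R_j)$ with boundary values $u$. By (\ref{eq_green}) and V($\Phi$), we have $|u-u_j|\le CM\Psi(R_j)/t$ in this ball. Let $J$ be the largest index with $R_J\ge r$, and write
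$$u=u_0+\sum_{j=1}^J(u_j-u_{j-1})+(u-u_J).$$
Apply Theorem \ref{thm_sharp} to $u_0$ on $\cB(x,R_0)$ and to $u_j-u_{j-1}$ on $\cB(x,R_j)$. For the last term, use $\uT(x,r,R_J)\ge c$, which follows from OD.
\end{proof}

\section{Examples related to the Sierpi\'nski carpet}\label{sec_eg}

Let $\mathsf K\subseteq[0,1]^2$ be the Sierpi\'nski carpet. The unbounded carpet is $\mathsf K^\infty=\bigcup_{j\ge0}3^j\mathsf K$. For $\ell=3^j$, $j\in\mathbb Z$, it is a union of translates of $\ell\mathsf K$, called cells of size $\ell$. The carpet cable system is the union of the four sides of all cells of size $1$, and its length metric is comparable to the Euclidean metric. Both spaces satisfy V($\Phi$), HK($\Psi$) and the strongly recurrent condition; see \cite{BB92,BBK06} and \cite[Section 9]{GY24}.

We check AC($r_*$), with $r_*=0$ for the carpet and $r_*=1$ for the cable system. Part (i) is well known, say with constant $A_0$. For (ii), let $x\in X$ and $r>r_*$. Take $\ell=3^j\in(2r,6r]$ and a point $v\in\ell\mathbb Z^2$ nearest to $x$. The square $Q=v+(-\ell,\ell)^2$ contains $B(x,r)$, and $\overline Q$ lies within distance $13r$ of $x$. The cells of size $\ell$ in $\overline Q$ never consist of exactly two diagonally opposite ones. Hence their sides on $\partial Q$ form a path connected set $J\subseteq X$, and any path in $X$ enters and leaves $Q$ through $J$. Let $A=\max\{14,2A_0+2\}$. Join two given points of $X\cap S(x,Ar)$ by a path of length at most $2A_0Ar$. If it meets $Q$, replace the part between its first and last visits to $J$ by a path in $J$. This proves (ii).

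Therefore Theorems \ref{thm_main} and \ref{thm_sharp} and Corollary \ref{cor_hk} hold on both spaces, and Theorem \ref{thm_coord} holds on $\mathsf K^\infty$. In particular, $H$ embeds $\mathsf K$ in the plane. The same verification applies to the planar generalized Sierpi\'nski carpets of \cite{BB99}.

Since HK($\Psi$) is stable \cite{BBK06,GHL15}, the results also hold for any strongly local regular Dirichlet form comparable to the standard one. This covers uniformly elliptic measurable coefficients on the carpet, and arbitrary conductances bounded above and below on the cable system, with $\cH_k$ depending on the coefficients.

Finally, the standard form on $\mathsf K^\infty$ is invariant up to a constant factor under $x\mapsto3x$; see \cite{BBKT10}. By uniqueness, each $\cH_k$ is invariant under this dilation. If we normalize $H(0)=0$, then $H(3x)=TH(x)$ for an invertible $2\times2$ matrix $T$.

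\end{document}
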